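\documentclass[12pt]{amsart}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\title[Solitary waves on water of infinite depth]{Infinitely many solitary capillary-gravity waves\\ on water of infinite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional irrotational water waves with gravity and surface tension, in infinite depth. For every speed slightly below the minimal speed of linear waves, and for every integer~$N\ge1$, we construct a solitary wave made of~$N$ wave packets. We also obtain a steady wave that joins still water to an infinite train of packets.

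Infinite multiplicity of solitary waves was known in finite depth, through a reduction to ordinary differential equations. Here that reduction is replaced by a nonlocal glueing argument.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to produce multibump solitary waves on water of infinite depth. The number of bumps is arbitrary, and all these waves travel at one and the same speed.\medskip

The setting is as follows. We choose units in which gravity, density and surface tension are equal to~$1$. In a frame moving with speed~$c$, the fluid fills a domain~$\Omega=\{y_2<\eta(y_1)\}$, and its stream function satisfies
\begin{equation}\label{WW}
\begin{cases}
\Delta\Psi=0 & \text{in }\Omega,\\
\Psi=0\quad\text{and}\quad \frac12|\nabla\Psi|^2+\eta-\kappa=\frac{c^2}2 & \text{on }\partial\Omega,\\
\nabla\Psi\to(0,c) & \text{as } y_2\to-\infty,
\end{cases}
\end{equation}
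where~$\kappa=\eta''(1+\eta'^2)^{-3/2}$. A solution is a \emph{solitary wave} if~$\eta$ vanishes at~$\pm\infty$. Linear waves of wavenumber~$\xi$ have~$c^2=(1+\xi^2)/|\xi|\ge2$. We work just below this threshold, taking
\begin{equation}\label{SPEED}
c^2=2-\e^2
\end{equation}
with~$\e>0$ small.

We describe~$\Omega$ by the conformal map from the lower half-plane whose derivative tends to~$1$ at infinite depth. This map is unique up to a horizontal translation of the half-plane. Let~$w(x)$ be the height of the image of~$x\in\R$, and let~$\Lambda:=(-\partial_x^2)^{1/2}$. The derivative of the map on~$\R$ is~$1+\Lambda w+iw'$, and~\eqref{WW} becomes
\begin{equation}\label{BER}
(c^2-2w+2\kappa)\,\big(w'^2+(1+\Lambda w)^2\big)=c^2 .
\end{equation}
Solitary waves are obtained as critical points of the nonlocal energy
\begin{equation}\label{ENE}
\begin{split}
&J(w):=\int_\R F(w,w',\Lambda w)\,dx,\\
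&F(u_0,u_1,u_2):=\frac{u_0^2(1+u_2)}2+\sqrt{u_1^2+(1+u_2)^2}-1-u_2-\frac{c^2}2\,u_0u_2 .
\end{split}
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{MAIN}
There exist~$\e_0$, $C>0$ with the following property. Let~$\e\in(0,\e_0)$, let~$c$ be as in~\eqref{SPEED} and let~$N\ge1$ be any integer. Then~\eqref{WW} has a solitary wave, with~$(1+x^2)\,w\in C^{2,1/2}(\R)$, such that
\begin{equation}\label{SHAPE}
\sup_{x\in\R}\Big|w(x)-\frac{4\e}{\sqrt{11}}\sum_{j=1}^N\sech(\e x-X_j)\cos(x+\theta_j)\Big|\le C\e^{15/8}
\end{equation}
for some real numbers~$X_j$ and~$\theta_j$ satisfying, for~$1\le j<N$,
\begin{equation}\label{GAPS}
\Big|X_{j+1}-X_j-\log\frac1\e-3\log\log\frac1\e\Big|\le C\qquad\text{and}\qquad|\theta_{j+1}-\theta_j|\le\e^{1/2}.
\end{equation}
In particular, there are infinitely many geometrically distinct solitary waves of speed~$c$.
\end{theorem}

The essential point is that~$\e_0$ and~$C$ do not depend on~$N$. This also gives a solution of heteroclinic type.

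\begin{theorem}\label{FRONT}
For~$\e\in(0,\e_0)$, problem~\eqref{WW} has a solution such that~$w(x)\to0$ as~$x\to-\infty$ and for which~\eqref{SHAPE} and~\eqref{GAPS} hold with~$N=\infty$.
\end{theorem}

In finite depth, small solutions lie on a finite-dimensional center manifold. With this tool, waves with one packet were found by Iooss and Kirchg\"assner~\cite{IKg}. Infinitely many multibump waves were then found by Buffoni, Groves and Toland~\cite{BGT} and by Buffoni and Groves~\cite{BG}. The theorem in~\cite{BG}, where the depth may be large but is finite, is the closest precedent of Theorem~\ref{MAIN}.\medskip

In infinite depth, the center manifold reduction fails, because the spatial dynamics has essential spectrum through the origin. Solitary waves were computed in~\cite{LH,VD}, and Iooss and Kirrmann~\cite{IK} proved that there are two of them, each with a single packet. Constructions by minimization were given in~\cite{B,GW}, and three-dimensional waves with one packet were obtained in~\cite{BGW}. Both gravity and surface tension are needed, see~\cite{IT}.

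Waves with several packets have been computed in infinite depth, see~\cite{WVM}. As far as we are aware, their existence had not been proved, even for~$N=2$, and it was not known whether a given speed can carry infinitely many solitary waves. The recent constructions of quasiperiodic waves in infinite depth~\cite{QP} and of asymmetric periodic waves with vorticity~\cite{WYZ} concern waves that do not decay.\medskip

Infinite depth also changes the mechanism. Solitary waves decay only like~$x^{-2}$, see~\cite{Sun,ADG,Wh}, and their far tails do not oscillate. Hence one cannot lock two remote copies of a wave through their oscillating tails, as is done in finite depth. Moreover, each packet feels all the others.\medskip

We deal with this by adapting the strategy of Dipierro, Patrizi and Valdinoci~\cite{DPV} for multibump orbits of fractional systems. There, the transitions are confined to windows, and the constraints are shown to be inactive by translating a piece of the orbit. The translated piece is glued back along a long ``clean interval'', on which the orbit is nearly at rest and across which the nonlocal interaction is small. We follow this scheme, although the estimates of~\cite{DPV}, which concern minimizers and operators of order larger than one, do not apply to~\eqref{ENE}.

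Other ingredients are borrowed as well. The energy~\eqref{ENE} is the capillary version of that of Babenko~\cite{Ba}, see~\cite{BDT}. The splitting of frequencies is in the spirit of~\cite{G,BGW}. The mean flow term in the envelope equation was derived formally in~\cite{Dy,Ho,ADG}. The finite-dimensional reduction goes back to~\cite{FW}, and reduced energies of interacting bumps are maximized in~\cite{KW}.

We do not address the symmetry or the stability of our waves.\medskip

The paper is arranged in this way. Section~\ref{S:HEU} describes the proof informally. Section~\ref{S:TOOL} introduces the function spaces, and Section~\ref{S:MOD} derives the envelope equation. In Section~\ref{S:CON} we build trains of packets with prescribed positions and phases. Clean intervals appear in Section~\ref{S:CLEAN} and are used for the glueing estimate of Section~\ref{S:GLUE}. The two theorems are proved in Sections~\ref{S:MAX} and~\ref{S:FRONT}.

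\section{Some heuristics on Theorem~\ref{MAIN} and on the role of the mean flow}\label{S:HEU}

This section is only a guide and is not used in the proofs.

Consider packets with positions~$X_j$ and phases~$\theta_j$. Up to a factor~$\e^3$ and an additive constant, their energy is approximately
$$-C_0\sum_j e^{-(X_{j+1}-X_j)}\cos(\theta_{j+1}-\theta_j)+\e\sum_{j<k}\frac{C_1}{(X_k-X_j)^2},$$
with~$C_0$, $C_1>0$. The first sum comes from the overlap of the envelopes and is attractive for packets in phase. The second one comes from the mean flow that each packet induces in the deep fluid, and is repulsive. The two forces balance at the distance in~\eqref{GAPS}. We therefore minimize in the phases, and then maximize in the positions, keeping each gap in a window around that distance.

The difficulty is to show that no gap reaches the edge of its window. To change one gap, one has to move all the envelopes on its right. Moving an envelope without its carrier wave is not a symmetry of the problem, so each of these packets produces an error. For large~$N$, the sum of the available bounds exceeds the gain.

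However, if the displacement is a whole number of wavelengths, the outcome is a true translation of the right part of the train. Then only the interaction across the gap should matter. We estimate it by opening the gap until it contains a clean interval. There, the conservation of flow force gives a bound that does not depend on~$N$.

\section{Toolbox}\label{S:TOOL}

From now on~$\e$ is small, $\ell:=\log(1/\e)$ and~$X:=\e x$. We write~$D:=-i\partial_x=\e D_X$ and~$\Lambda=|D|=\e\Lambda_X$. \emph{All constants, including those in~$O(\cdot)$, are independent of~$\e$ and~$N$.}

Let~$F_0$, $F_1$, $F_2$ be the partial derivatives of~$F$, evaluated at~$(w,w',\Lambda w)$. Let~$\tilde F_0$, $\tilde F_1$, $\tilde F_2$ be their nonlinear parts. Then
\begin{equation}\label{GRAD}
J'(w)=F_0-F_1'+\Lambda F_2=m(D)w+n(w),
\end{equation}
where~$m(\xi):=1+\xi^2-c^2|\xi|$ and~$n(w):=\tilde F_0-\tilde F_1'+\Lambda\tilde F_2$. The following classical fact is proved in Appendix~\ref{A:BAB}.

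\begin{lemma}\label{BAB}
If~$(1+x^2)\,w\in C^{2,1/2}(\R)$, the norm~$\|w\|_{C^{2,1/2}}$ is small and~$J'(w)=0$, then~$w$ describes a solitary wave.
\end{lemma}

A \emph{configuration} is a point~$\Theta=(X_j,\theta_j)_{j=1}^N$ of the set
$$\cD:=\big\{\Theta\in\R^{2N}\;:\; d_h:=X_{h+1}-X_h>\ell-1\ \text{ for } 1\le h<N\big\}.$$
The indices~$j$, $k$ label packets, and~$h$, $l$ label gaps. The vector field
$$R_h:=\sum_{j>h}\big(\e\,\partial_{X_j}-\partial_{\theta_j}\big)$$
translates rigidly, with unit speed in~$x$, the packets in~\eqref{SHAPE} that lie to the right of gap~$h$. We fix a smooth function~$\chi$, equal to~$0$ on~$(-\infty,-1]$ and to~$1$ on~$[1,\infty)$, and we set
$$z_h:=\frac{X_h+X_{h+1}}2,\qquad \chi_h:=\chi(X-z_h),\qquad\rho_h:=1+(X-z_h)^2 .$$

A \emph{family} is a smooth function on~$\cD\times\R$ which is bounded, with each of its derivatives, as long as~$\Theta$ stays in a compact set. We measure families by norms of the form
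\begin{equation}\label{NORM}
\sup_{\Theta\in\cD}\Big(\|f\|_B+\max_h\|\rho_h\,\delta_hf\|_B\Big).
\end{equation}

\begin{definition}
The following spaces are the completions of the families for which~\eqref{NORM} is finite:
\begin{itemize}
\item $\cY^k$, where~$B=C^{k,1/2}$ in the variable~$x$ and~$\delta_h:=R_h+\chi_h\partial_x$;
\item $\cX^k_\nu$, for~$\nu\in\Z$, where~$B=C^k$ in the variable~$X$ and~$\delta_h:=R_h+\chi_h(\e\partial_X+i\nu)$.
\end{itemize}
We write~$\cX^k:=\cX^k_1$. Likewise, $\cS$ is the space of sequences~$\alpha=(\alpha_j(\Theta))_{j=1}^N$ with norm
$$\sup_{\Theta,\,j}\Big(|\alpha_j|+\max_h\rho_h(X_j)\,|R_h\alpha_j|\Big).$$
\end{definition}

The elements of~$\cX^k_\nu$ are amplitudes of~$e^{i\nu x}$. The second term in~\eqref{NORM} says that, when the right part of the train is translated, $f$ follows it up to an error concentrated near the cut.

By the Leibniz rule, $\cY^k$ is a Banach algebra and the product maps~$\cX^k_\nu\times\cX^k_{\nu'}$ into~$\cX^k_{\nu+\nu'}$. Conjugation maps~$\cX^k_\nu$ onto~$\cX^k_{-\nu}$. The linear operators that we need are covered by the next result, proved in Appendix~\ref{A:OP}.

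\begin{lemma}\label{OP}
The following operators are bounded, uniformly in~$\e$ and~$N$.
\begin{enumerate}[(i)]
\item $a(D)+\Lambda b(D):\cY^{k+r}\to\cY^k$, if~$a$ is a smooth symbol of integer order~$r$, $b\in C_0^\infty(\R)$ and~$k$, $k+r\ge0$. This includes~$\partial_x$ and~$\Lambda$, with~$r=1$.
\item $\partial_X:\cX^{k+1}_\nu\to\cX^k_\nu$ and~$\Lambda_X:\cX^{k+2}_0\to\cX^k_0$.
\item For~$p\in C_0^\infty(\R)$, the map~$A\mapsto e^{i\nu x}p(D)A$ from~$\cX^0_\nu$ to~$\cY^k$, the map~$f\mapsto p(D)(e^{-i\nu x}f)$ from~$\cY^0$ to~$\cX^0_\nu$, and~$p(D)$ on~$\cX^k_\nu$.
\end{enumerate}
Moreover, $p(D)=p(\e D_X)$ differs from its Taylor polynomial of degree~$r-1$ at the origin by an operator of norm~$O(\e^r)$ from~$\cX_\nu^{k+r+1}$ to~$\cX^k_\nu$.
\end{lemma}

\begin{remark}\label{FIXED}{\rm
For a fixed~$\Theta$ and any~$\mu\ge0$, the product rules and Lemma~\ref{OP} remain valid with~\eqref{NORM} replaced by~$\|f\|_B+\mu\|(1+X^2)f\|_B$. The constants do not depend on~$\mu$. The proof is the same, without the commutator terms.}\end{remark}

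\section{A bit of modulation theory}\label{S:MOD}

Here we eliminate the frequencies away from~$\pm1$. Take even real functions~$\psi$, $\tilde\psi\in C_0^\infty((-\frac1{10},\frac1{10}))$, with~$\psi=1$ near~$0$ and~$\tilde\psi=1$ near the support of~$\psi$. We define
$$EA:=2\re\big(e^{ix}\tilde\psi(D)A\big),\qquad \Pi f:=\psi(D)(e^{-ix}f),\qquad G:=\frac{1-\psi(D-1)-\psi(D+1)}{m(D)} .$$
Near the origin,
$$\frac1{m(\xi)}=\frac{1+\xi^2+c^2|\xi|}{(1+\xi^2)^2-c^4\xi^2}.$$
Hence Lemma~\ref{OP} shows that~$E:\cX^0\to\cY^2$, $\Pi:\cY^0\to\cX^0$ and~$G:\cY^0\to\cY^2$ are uniformly bounded. It also shows that~$n:\cY^2\to\cY^0$ is analytic on a fixed ball around~$0$.

\begin{lemma}\label{MOD}
Let~$(A,g)$ range in a fixed ball of~$\cX^2\times\cY^2$ centered at the origin. Then the equation
\begin{equation}\label{EQV}
v=\e^5g-G\,n(\e EA+v)
\end{equation}
has a unique small solution~$v\in\cY^2$, and
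\begin{equation}\label{RED}
v=O(\e^2)\ \text{ in }\cY^2,\qquad \e^{-3}\,\Pi\, n(\e EA+v)=T_\e(A)+O(\e^2)\ \text{ in }\cX^0 .
\end{equation}
Both terms~$O(\e^2)$ vanish at~$(A,g)=(0,0)$ and have Lipschitz constant~$O(\e^2)$.

Here~$T_\e:\cX^2\to\cX^0$ is a cubic map, which differs from~$-\frac{11}2|A|^2A$ by a cubic map of norm~$O(\e)$. If~$A$ is bounded in each~$\cX^k$, then, in~$\cX^0$,
\begin{equation}\label{DYS}
T_\e(A)=-\frac{11}2|A|^2A+\e\Big(t_1|A|^2D_XA+t_2A^2D_X\bar A-8A\,\Lambda_X|A|^2\Big)+O(\e^2),
\end{equation}
for some real constants~$t_1$ and~$t_2$.
\end{lemma}

\begin{proof}
The contraction principle gives~$v$ as an analytic function of~$(\e EA,\e^5g)$. The term~$g$ changes~$n(\e EA+v)$ by~$O(\e^6)$, so we may take~$g=0$ and expand in powers of~$\e EA$.

The term of degree~$r$ has its spectrum within~$r/10$ of the integers with the parity of~$r$. Thus~$\Pi$ annihilates the terms of degree~$2$ and~$4$. The terms of degree at least~$5$ add up to~$O(\e^5)$. This proves~\eqref{RED}, with
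$$T_\e(A):=\Pi\Big(n_3(EA)-n_2'(EA)\big[G\,n_2(EA)\big]\Big).$$
Here~$n_2$ and~$n_3$ are the gradients of the cubic and quartic parts of~$J$, namely of
$$\frac12\int(w^2-w'^2)\,\Lambda w\,dx\qquad\text{and}\qquad\int\Big(\frac{w'^2(\Lambda w)^2}2-\frac{w'^4}8\Big)dx.$$
In particular,
\begin{equation}\label{N2}
n_2(w)=w\Lambda w+(w'\Lambda w)'+\tfrac12\Lambda(w^2-w'^2).
\end{equation}

Separating the harmonics, we write~$T_\e(A)$ as a finite sum of terms of the two types
$$p_0\big[\,p_1A\cdot q(p_2A\cdot p_3\bar A)\big]\qquad\text{and}\qquad p_0\big[\,p_1\bar A\cdot p_4(p_2A\cdot p_3A)\big].$$
The~$p_r$ are multipliers~$p_r(D)$ with symbols in~$C^\infty_0$, and~$q=a(D)+\e\Lambda_Xb(D)$ with~$a$, $b\in C_0^\infty$. All symbols depend smoothly on~$\e^2$. Since~$q$ acts only on amplitudes with~$\nu=0$, we can expand each factor by Lemma~\ref{OP}. This gives the two expansions of~$T_\e$, apart from the values of the coefficients. These are real, because the reflection~$x\mapsto-x$ shows that~$T_\e$ commutes with~$A(X)\mapsto\bar A(-X)$.

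For the leading coefficient we take~$A$ constant and~$c^2=2$. By~\eqref{N2},
$$n_2(EA)=2|A|^2+2\re(A^2e^{2ix}),$$
and~$m(0)=m(2)=1$. Also, if~$v=v_0+2\re(v_2e^{2ix})$ with constant~$v_0$ and~$v_2$, the coefficient of~$e^{ix}$ in~$n_2'(EA)[v]$ is~$2v_0A+2v_2\bar A$. Hence the mean contributes~$-4|A|^2A$ and the second harmonic contributes~$-2|A|^2A$. The quartic density has average~$|A|^4/4$, so~$n_3$ contributes~$\frac12|A|^2A$. The total is~$-\frac{11}2|A|^2A$.

Finally, $\Lambda$ acts on low frequencies in three places. In the last term of~\eqref{N2}, it acts on the mean of~$w^2-w'^2$ with~$w=EA$, which vanishes at leading order. In~$n_2'(w)[v_0]$, the function~$\Lambda v_0$ is multiplied by~$w+w''$, which also vanishes at leading order. The only contribution of order~$\e$ therefore comes from~$1/m(\xi)=1+2|\xi|+\dots$. It turns~$-4|A|^2A$ into~$-4A\,(1+2\e\Lambda_X)|A|^2$, which gives the coefficient~$-8$.
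\end{proof}

\section{Constrained wave trains}\label{S:CON}

The function~$Q:=\frac2{\sqrt{11}}\sech$ solves~$-Q''+Q=\frac{11}2Q^3$. For~$\Theta\in\cD$ we set
$$Q_j:=e^{i\theta_j}Q(X-X_j),\qquad U:=\sum_jQ_j,\qquad Y_{j,a}:=\partial_{j,a}Q_j,$$
where~$\partial_{j,1}:=\partial_{X_j}$ and~$\partial_{j,2}:=\partial_{\theta_j}$. We use the pairing~$(A,B):=2\re\int A\bar B\,dX$. Let also
$$Z_{j,1}:=e^{i\theta_j}\zeta_1(X-X_j),\qquad Z_{j,2}:=ie^{i\theta_j}\zeta_2(X-X_j),\qquad \hat Z_{j,a}:=2\re(e^{ix}Z_{j,a}).$$
Here~$\zeta_1$, $\zeta_2\in C_0^\infty((-1,1))$ are real, $\zeta_1$ is odd and~$\zeta_2$ is even. They are normalized so that the~$2\times2$ matrix~$(Y_{j,a},Z_{j,b})$ is the identity. Notice that~$(Q_j,Z_{j,a})=0$ and~$\delta_hZ_{j,a}=0$.

We record two rules for estimating the norms~\eqref{NORM}. First,
$$\delta_hQ_j=(\chi_h-\mathbf 1_{j>h})(\e\partial_X+i)Q_j,$$
and this vanishes unless~$|X-z_h|\le|X-X_j|$. Hence
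\begin{equation}\label{RULE1}
|Q_j|+\rho_h|\delta_hQ_j|\le Ce^{-\frac{15}{16}|X-X_j|},
\end{equation}
and the same is true for each derivative of~$Q_j$. In particular~$U$ is bounded in each~$\cX^k$.

Second, for amplitudes~$g_j$ with~$\nu=0$ we have~$R_h\int g_j\,dX=\int(\delta_hg_j+\e g_j\,\partial_X\chi_h)\,dX$. Since~$\rho_h(X_j)\le2\rho_h(X)(1+|X-X_j|^2)$, it follows that
\begin{equation}\label{RULE2}
\Big\|\Big(\int g_j\,dX\Big)_j\Big\|_\cS\le C\sup_{\Theta,j,h}\int(1+|X-X_j|^2)\big(|g_j|+\rho_h|\delta_hg_j|\big)\,dX .
\end{equation}

We now invert the operator~$L\phi:=-\phi''+\phi-\frac{11}2(2|U|^2\phi+U^2\bar\phi)$, where the derivatives are taken in~$X$.

\begin{lemma}\label{LIN}
The system
\begin{equation}\label{LINS}
L\phi-\sum_{j,a}\alpha_{j,a}Z_{j,a}=g,\qquad(\phi,Z_{j,a})=\beta_{j,a}
\end{equation}
has a unique bounded solution for each bounded continuous~$g$ and each~$\beta$. If~$\rho=1$, or~$\rho=1+(X-z)^2$ with~$z\in\R$, then
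\begin{equation}\label{LINE}
\|\rho\phi\|_{C^2}+\max_j\rho(X_j)|\alpha_j|\le C\Big(\|\rho g\|_{C^0}+\max_j\rho(X_j)|\beta_j|\Big).
\end{equation}
Also, the solution operator is uniformly bounded from~$\cX^0\times\cS$ to~$\cX^2\times\cS$.
\end{lemma}

\begin{proof}
For fixed~$\Theta$, the system is Fredholm of index zero in each weighted space, because~$U$ decays at infinity. So the first two claims follow once~\eqref{LINE} is proved as an a priori estimate. Testing with~$Z_{j,a}$ bounds~$\alpha_j$ by the values of~$\phi$ and~$g$ near~$X_j$, and the equation then controls~$\phi''$. It is thus enough to bound~$\|\rho\phi\|_{C^0}$.

If this were impossible, there would be a sequence with~$\e\to0$, with~$\|\rho\phi\|_{C^0}=1$ and with data tending to zero in the weighted norm. Choose~$X_*$ with~$|\rho\phi|(X_*)\ge\frac12$. The functions~$\rho(X_*)\phi(X_*+\cdot)$ are bounded by~$2(1+X^2)$, and a subsequence converges locally to some~$\phi_\infty\ne0$.

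If the distance of~$X_*$ from the packets diverges, then~$\phi_\infty''=\phi_\infty$, which is incompatible with polynomial growth. Otherwise, $\phi_\infty$ solves the homogeneous system for a single packet, and so it decays exponentially. Testing with the two functions~$Y_{j,a}$ shows that the multipliers vanish. The kernels of~$-\partial_X^2+1-6\sech^2$ and~$-\partial_X^2+1-2\sech^2$ are spanned by~$Q'$ and~$Q$, respectively. Hence~$\phi_\infty$ is a combination of the~$Y_{j,a}$, and the constraints give~$\phi_\infty=0$. This contradiction proves~\eqref{LINE}.

For the last claim we apply~$\delta_h$ to~\eqref{LINS}. The pair~$(\delta_h\phi,R_h\alpha)$ solves the same system, with data~$R_h\beta$ and
$$\delta_hg-(2\chi_h'\partial_X+\chi_h'')(\e\partial_X+i)\phi+\tfrac{11}2\big(2\phi\,\delta_h|U|^2+\bar\phi\,\delta_h(U^2)\big).$$
The additional terms are at most~$C\rho_h^{-1}\|\phi\|_{C^2}$. We conclude by~\eqref{LINE} with~$\rho=\rho_h$.
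\end{proof}

\begin{proposition}\label{TRAIN}
There exist~$\phi=O(\e^{7/8})$ in~$\cX^2$, $\alpha=O(\e^{7/8})$ in~$\cS$ and~$v=O(\e^2)$ in~$\cY^2$ such that, with~$A:=U+\phi$, the function
$$w:=\e EA+v=2\e\re(e^{ix}A)+v$$
satisfies
\begin{equation}\label{CONS}
J'(w)=f:=\e^3\sum_{j,a}\alpha_{j,a}\hat Z_{j,a}\qquad\text{and}\qquad\int w\,\hat Z_{j,a}\,dx=0\quad\text{for all }j,\,a.
\end{equation}
The map~$\Theta\mapsto(1+x^2)\,w\in C^{2,1/2}(\R)$ is smooth and~$2\pi$-periodic in each~$\theta_j$. A rigid translation of all the packets translates~$w$.
\end{proposition}

\begin{proof}
Let~$(\phi,\alpha)$ lie in the unit ball of~$\cX^2\times\cS$. The sum~$\sum\alpha_{j,a}Z_{j,a}$ is bounded in each~$\cX^k$, so~$(1+\partial_x^2)^2f=O(\e^5)$ in~$\cY^0$. The symbol of~$G$ vanishes near~$\pm1$, so~$G$ is the product of~$(1+\partial_x^2)^2$ and an operator as in Lemma~\ref{OP}(i). Therefore~$Gf=O(\e^5)$ in~$\cY^2$. Let~$v$ be given by Lemma~\ref{MOD} with~$\e^5g=Gf$, so that~$v=G(f-n(w))$.

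We impose the envelope equation
\begin{equation}\label{ENV}
(D_X^2+\e D_X+1)A=\e^{-3}\,\Pi\big(f-n(w)\big).
\end{equation}
The symbol on the left has no real zeros, so~\eqref{ENV} implies~$\tilde\psi(D)A=A$. Since~$m(1+\xi)=\xi^2+\e^2\xi+\e^2$ for~$\xi>-1$, it also implies
$$m(D)\,\e EA=\big(\psi(D-1)+\psi(D+1)\big)\big(f-n(w)\big).$$
Adding the equation for~$v$, we get~$J'(w)=f$.

By Lemma~\ref{OP}, $\e^{-3}\Pi f=\sum\alpha_{j,a}Z_{j,a}+O(\e^2)$ in~$\cX^0$. We also claim that
\begin{equation}\label{PAIR}
\int w\,\hat Z_{j,a}\,dx=(A,Z_{j,a})+O\big(\e^2+\e\|\phi\|\big)\qquad\text{in }\cS.
\end{equation}
Indeed, the left-hand side is
$$(\tilde\psi(D)A,Z_{j,a})+2\re\int e^{2iX/\e}\,Z_{j,a}\,\tilde\psi(D)A\,dX+\int v\,\hat Z_{j,a}\,dx .$$
In the first term we use the Taylor expansion in Lemma~\ref{OP}. In the second we integrate by parts twice. In the third we move one factor~$1+\partial_x^2$ from~$G$ to~$\hat Z_{j,a}$, which gains a factor~$\e$. Then~\eqref{PAIR} follows from~\eqref{RULE2}. The same argument applies with~$\partial_{j,b}Z_{j,a}$ in place of~$Z_{j,a}$.

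By Lemma~\ref{MOD}, equation~\eqref{ENV} and the constraints now take the form
\begin{equation}\label{FIX}
\begin{split}
L\phi-\sum_{j,a}\alpha_{j,a}Z_{j,a}&=-\cE_0-\e\cE_1+O\big(\e^2+\e\|\phi\|+\|\phi\|^2\big),\\
(\phi,Z_{j,a})&=-(U,Z_{j,a})+O\big(\e^2+\e\|\phi\|\big),
\end{split}
\end{equation}
where
\begin{align*}
\cE_0&:=-\tfrac{11}2\Big(|U|^2U-\sum_k|Q_k|^2Q_k\Big),\\
\cE_1&:=D_XU+t_1|U|^2D_XU+t_2U^2D_X\bar U-8U\Lambda_X|U|^2 .
\end{align*}
The remainders in~\eqref{FIX} have Lipschitz constant~$O(\e+\|\phi\|)$ with respect to~$(\phi,\alpha)$.

The term~$\cE_1$ is bounded in~$\cX^0$. Each monomial in~$\cE_0$, and each nonzero term of~$(U,Z_{j,a})$, involves two different packets. For~$j\ne k$ we have~$|X-X_j|+|X-X_k|\ge\ell-1$. We split the exponent in~\eqref{RULE1} as~$\frac78+\frac1{16}$, using the first part for smallness and the second one to sum over the indices. This shows that~$\cE_0$ and~$(U,Z_{j,a})$ are~$O(\e^{7/8})$ in~$\cX^0$ and~$\cS$, respectively. Lemma~\ref{LIN} and the contraction principle then give a solution of~\eqref{FIX} of size~$O(\e^{7/8})$.

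For fixed~$\Theta$, the same proof works in the norms of Remark~\ref{FIXED}, with the analogous norm on sequences. Taking~$\mu=0$ gives uniqueness of the small solution for each~$\Theta$, and hence periodicity and translation covariance. Next we take~$\mu>0$ so small, depending on~$\Theta$, that the bounds on~$U$ and on the data of~\eqref{FIX} persist. This gives the decay of~$w$. The implicit function theorem in this weighted space gives the smooth dependence on~$\Theta$.
\end{proof}

We can now define the reduced energy~$W(\Theta):=\e^{-3}J(w)$. Its main part is built from
$$I(d):=\int Q^3(X)\,Q(X-d)\,dX\qquad\text{and}\qquad V:=-8\,\Lambda_X(Q^2*Q^2).$$
As~$d\to+\infty$, we have~$11\,I(d)=C_0e^{-d}+O(e^{-2d})$ for some~$C_0>0$, and this expansion can be differentiated. The kernel of~$\Lambda_X$ away from the origin is~$-1/(\pi X^2)$. Hence, with~$M:=\int Q^2$,
\begin{equation}\label{VAS}
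V'(d)=-\frac{16M^2}{\pi d^3}\,(1+o(1))\qquad\text{and}\qquad V''(d)=O(d^{-4}).
\end{equation}
We set~$\omega_h:=\theta_{h+1}-\theta_h$ and
$$W_0:=-C_0\sum_he^{-d_h}\cos\omega_h+\e\sum_{j<k}V(X_k-X_j),\qquad H:=W-W_0 .$$

\begin{proposition}\label{FORCE}
If~$\Theta$ is a critical point of~$W$, then~$J'(w)=0$. Moreover, on~$\cD$,
\begin{equation}\label{HEST}
|\partial_{j,a}H|\le C\e^{7/4}\qquad\text{and}\qquad|R_h\partial_{j,a}H|\le\frac{C\e^{7/4}}{(1+|j-h|)^2}.
\end{equation}
\end{proposition}

\begin{proof}
All the error terms below are measured in~$\cS$. Differentiating the constraints in~\eqref{CONS}, we find
$$\partial_{j,b}W=\sum_{k,a}\alpha_{k,a}\int\hat Z_{k,a}\,\partial_{j,b}w\,dx=-\sum_a\alpha_{j,a}\int w\,\partial_{j,b}\hat Z_{j,a}\,dx .$$
By~\eqref{PAIR}, the last integral is~$(Q_j,\partial_{j,b}Z_{j,a})+O(\e^{7/8})$, and~$(Q_j,\partial_{j,b}Z_{j,a})=-(Y_{j,b},Z_{j,a})$. Thus~$\alpha$ vanishes at critical points of~$W$, and
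$$\partial_{j,a}W=\alpha_{j,a}+O(\e^{7/4}).$$

Next we pair the first equation in~\eqref{FIX} with~$Y_{j,a}$. Each monomial in~$LY_{j,a}$ involves packet~$j$ and another packet. So~\eqref{RULE1} and~\eqref{RULE2} give~$(L\phi,Y_{j,a})=(\phi,LY_{j,a})=O(\e^{7/4})$. The terms containing~$Z_{k,b}$ with~$k\ne j$ obey the same bound. Therefore
$$\alpha_{j,a}=(\cE_0,Y_{j,a})+\e\,(\cE_1,Y_{j,a})+O(\e^{7/4}).$$

The monomials of~$\cE_0$ with exactly two factors from packet~$j$ contribute
$$-\frac{11}2\sum_{k\ne j}\partial_{j,a}\big(Q_k,|Q_j|^2Q_j\big)=-11\sum_{k\ne j}\partial_{j,a}\Big(I(X_k-X_j)\cos(\theta_k-\theta_j)\Big).$$
Up to~$O(\e^{7/4})$, this is the derivative of the first sum in~$W_0$. Here we use that~$R_h$ annihilates a pair term unless gap~$h$ separates~$j$ from~$k$, in which case~$\rho_h(X_j)\le1+|X_k-X_j|^2$.

In each remaining term of~$(\cE_0,Y_{j,a})$, no three of the four factors belong to the same packet. The distances from~$X$ to the four centers then add up to at least~$2(\ell-1)$. By~\eqref{RULE1} and~\eqref{RULE2}, the sum of these terms is~$O(\e^{7/4})$.

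In the local terms of~$(\cE_1,Y_{j,a})$, we may replace~$U$ by~$Q_j$ with an error~$O(\e^{7/8})$. What remains is~$ie^{i\theta_j}$ times a real odd function of~$X-X_j$, which is orthogonal to~$Y_{j,1}$ and~$Y_{j,2}$. In the nonlocal term, we may replace~$|U|^2$ by~$\sum_k|Q_k|^2$ and the outer factor~$U$ by~$Q_j$, with the same error. This leaves
$$-8\sum_k\int\partial_{j,a}|Q_j|^2\;\Lambda_X|Q_k|^2\,dX=\sum_{k\ne j}\partial_{j,a}V(X_k-X_j),$$
since the term~$k=j$ vanishes by parity.

Altogether~$(\partial_{j,a}H)_j=O(\e^{7/4})$ in~$\cS$, which implies~\eqref{HEST}.
\end{proof}

\section{Clean intervals and flow force}\label{S:CLEAN}

The first estimate in~\eqref{HEST} cannot be summed over~$j$. The missing information comes from gaps in which the surface is almost flat. The next definition plays the role of the clean intervals of~\cite{DPV}.

\begin{definition}
Gap~$h$ is \emph{clean} if~$d_h\ge\e^{-1/8}$. Its \emph{clean interval} is then~$\{|x-z_h/\e|\le2\lambda\}$, where~$\lambda:=\e^{-9/8}/20$.
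\end{definition}

\begin{lemma}\label{FLAT}
On a clean interval, $w$, $w'$, $w''$ and~$\Lambda w$ are~$O(\e^{11/4})$.
\end{lemma}

\begin{proof}
Let~$I_r:=\{|X-z_h|\le\e^{-1/8}/r\}$. On~$I_3$ the functions~$U$, $\cE_0$ and~$\cE_1$ are smaller than any power of~$\e$. So~\eqref{FIX} gives~$-\phi''+\phi=O(\e^{7/4})$ there. Since~$|\phi|\le1$, the maximum principle yields~$A=O(\e^{7/4})$ on~$I_4$.

The operators~$E$ and~$\Lambda E$ have Schwartz kernels in the variable~$x$. Hence~$\e EA$, $\e\Lambda EA$ and their derivatives are~$O(\e^{11/4})$ on~$I_5$.

It remains to improve the bound~$v=O(\e^2)$. By what we have just shown, $\tilde F_0$, $\tilde F_1$ and~$\tilde F_2$ are~$O(\e^4)$ in~$C^{1,1/2}(I_5)$, and they are~$O(\e^2)$ on~$\R$. We have
$$v=Gf-G\tilde F_0+G\partial_x\tilde F_1-G\Lambda\tilde F_2 .$$
The kernels of these operators, and their derivatives, are~$O(x^{-2})$ at infinity. Thus~$v=O(\e^4+\e^2/\lambda)=O(\e^3)$ in~$C^{2,1/2}(I_6)$. In the same way~$\Lambda v=O(\e^3)$ on~$I_7$, which contains the clean interval.
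\end{proof}

\begin{proposition}\label{FLOW}
On~$\cD$ we have
\begin{align}
|R_hR_lW|&\le C\e^{-3}\,|h-l|^{-2}&&\text{if } h\ne l,\label{FAR}\\
|R_hW|&\le C\e^{17/8}&&\text{if gap $h$ is clean.}\label{CLEAN}
\end{align}
\end{proposition}

\begin{proof}
We first express~$R_hW$ as a flux through gap~$h$. Applying~$R_h$ to the constraints gives~$\int\hat Z_{j,a}\,\delta_hw\,dx=0$. Hence
$$\e^3R_hW=\int f\,R_hw\,dx=-S,\qquad\text{where}\quad S:=\int J'(w)\,\chi_h\,w'\,dx .$$
Choose the origin so that~$z_h=0$ for the configuration under study. Since~$J'(w)$ vanishes between the packets, we may replace~$\chi_h$ by~$\chi(x)$, for this and all nearby configurations. By~\eqref{GRAD},
\begin{equation}\label{FF}
S=\int\chi'\,(w'F_1-F)\,dx+B(F_2,w),\qquad B(g_1,g_2):=\int g_1\,\big(\Lambda(\chi g_2')-\chi\Lambda g_2'\big)\,dx .
\end{equation}
This is the flow force in our variables.

The commutator in~$B$ has kernel~$\frac{\chi(x)-\chi(y)}{\pi(x-y)^2}$. We split it with a smooth cutoff that equals~$1$ on~$[-2,2]^2$ and is supported in~$[-3,3]^2$. In the outer part we integrate by parts in~$y$. This gives
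$$B(g_1,g_2)=B_0(g_1,g_2)+\iint g_1(x)\,k(x,y)\,g_2(y)\,dx\,dy,$$
where~$|B_0(g_1,g_2)|\le C\|g_1\|_{C^0([-3,3])}\|g_2\|_{C^2([-3,3])}$ and~$k$ is smooth. For~$r=0,1$, direct differentiation gives
\begin{equation}\label{KER}
\begin{gathered}
\int|\partial_x^rk|\,dy\le\frac C{(1+|x|)^{2+r}},\qquad\int|\partial_y^rk|\,dx\le\frac C{(1+|y|)^{2+r}},\\
|\partial_x\partial_yk|\le\frac C{(|x|+|y|)^5}\quad\text{if }|x|,\,|y|\ge3 .
\end{gathered}
\end{equation}

To prove~\eqref{FAR}, we may assume~$l>h$, so that~$z_l\ge(l-h)(\ell-1)$. Let~$g$ be any of~$w$, $w'$, $\Lambda w$ and~$F_2$. Then
$$R_lg=\big(\delta_lg+g\,\partial_x\chi_l\big)-(\chi_lg)'.$$
Since~$w$ is bounded in~$\cY^2$, the first term is~$O(\rho_l^{-1})$, together with two derivatives when~$g=w$. By~\eqref{KER}, its contribution to~$R_lS$ is at most
$$Cz_l^{-2}+C\int(1+x^2)^{-1}\rho_l^{-1}\,dx\le Cz_l^{-2}.$$
The function~$\chi_lg$ is bounded and supported in~$\{x\ge(z_l-1)/\e\}$. Integrating by parts and using~\eqref{KER} with~$r=1$, we see that its contribution is also~$O(z_l^{-2})$. This proves~\eqref{FAR}.

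Now let gap~$h$ be clean. By Lemma~\ref{FLAT}, the first integral in~\eqref{FF} is~$O(\e^{11/2})$. The spectrum of~$EA$ stays away from zero, so~$\e EA=u'$ with~$u=O(\e)$. Let~$\sigma$ be a cutoff at scale~$\lambda$, equal to~$0$ for~$|x|\le\lambda$ and to~$1$ for~$|x|\ge2\lambda$. We write
$$w=(1-\sigma)w+(\sigma v-\sigma'u)+(\sigma u)'.$$
The first piece is~$O(\e^{11/4})$ in~$C^2$. The second is~$O(\e^2)$ and vanishes on~$[-\lambda,\lambda]$. The third is the derivative of a function which is~$O(\e)$ and vanishes on~$[-\lambda,\lambda]$.

The function~$F_2=-\frac{c^2}2w+O(\e^2)$ has a decomposition with the same bounds in~$C^0$. We insert both decompositions in~$B$ and move the derivatives in the third pieces onto~$k$. Then~\eqref{KER} gives
$$|S|\le C\Big(\e^{11/2}+\frac{\e^4}\lambda+\frac{\e^3}{\lambda^2}+\frac{\e^2}{\lambda^3}\Big)\le C\e^{41/8},$$
which is~\eqref{CLEAN}.
\end{proof}

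\section{Glueing two trains}\label{S:GLUE}

Let~$\tau_h^t\Theta$ be the configuration obtained by adding~$t$ to each~$X_j$ with~$j>h$, leaving all the phases unchanged. If~$t\in2\pi\e\Z$, then, modulo~$2\pi$ in the phases, $\tau_h^t$ coincides with the flow of~$R_h$ at time~$t/\e$. For such~$t$, we can cut the train and glue it back at a cost that does not depend on~$N$.

\begin{proposition}\label{GLUE}
If~$\Theta\in\cD$ and~$a\in2\pi\e\Z\cap[0,1]$, then
$$\big|H(\tau_h^a\Theta)-H(\Theta)\big|\le C\e^{9/8}.$$
\end{proposition}

\begin{proof}
If gap~$h$ is clean, \eqref{VAS} gives~$|R_hW_0|\le Ce^{-d_h}+C\e^2/d_h$. Combining this with~\eqref{CLEAN},
\begin{equation}\label{HCLEAN}
|R_hH|\le C\e^{17/8}\qquad\text{if gap $h$ is clean.}
\end{equation}
For~$t\ge0$, let~$\gamma(t):=H(\tau_h^{t+a}\Theta)-H(\tau_h^t\Theta)$. Integrating~\eqref{HCLEAN} along the flow of~$R_h$ for the time~$a/\e$, we obtain~$|\gamma(\e^{-1/8})|\le C\e^{9/8}$. Moreover,
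$$\gamma'(t)=\sum_{j>h}\Big(\partial_{X_j}H(\tau_h^{t+a}\Theta)-\partial_{X_j}H(\tau_h^t\Theta)\Big).$$
Each summand can be bounded in two ways. We can use the first estimate in~\eqref{HEST}, or we can integrate the second one along the flow of~$R_h$. Thus
$$|\gamma'(t)|\le C\e^{7/4}\sum_{r\ge1}\min\Big\{1,\frac1{\e r^2}\Big\}\le C\e^{5/4}.$$
It follows that~$|\gamma(0)|\le C\e^{9/8}+C\e^{5/4}\e^{-1/8}\le C\e^{9/8}$.
\end{proof}

Similar arguments control the dependence on the phases.

\begin{lemma}\label{PHASE}
On~$\cD$ we have~$|R_hH|\le C\e^{13/8}$ and~$\sum_l|R_hR_lH|\le C\e^{7/4}\ell$.
\end{lemma}

\begin{proof}
Summing the second estimate in~\eqref{HEST} over~$j>h$, we see that the derivative of~$t\mapsto R_hH(\tau_h^t\Theta)$ is~$O(\e^{7/4})$. We integrate up to~$t=\e^{-1/8}$ and use~\eqref{HCLEAN}. This gives the first claim.

For~$l\ge h$, summing the same estimate over~$j>l$ gives~$|R_hR_lH|\le C\e^{7/4}(1+|h-l|)^{-1}$. By symmetry this holds for all~$l$, and we use it when~$|h-l|\le\e^{-5}$. For the other values of~$l$ we use~$|R_hR_lH|\le C\e^{-3}|h-l|^{-2}$, which follows from~\eqref{FAR} and~\eqref{VAS}. The sum over~$l$ is then at most~$C\e^{7/4}\ell+C\e^2$.
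\end{proof}

\section{Max-min arguments and proof of Theorem~\ref{MAIN}}\label{S:MAX}

As coordinates on~$\cD$ we use~$\theta_1$, the phase differences~$\omega=(\om_h)$ and the numbers
$$s_j:=X_j+\e\theta_j .$$
In these coordinates~$\partial_{\omega_h}=-R_h$ and~$d_h=s_{h+1}-s_h-\e\omega_h$. By translation invariance, $W=W(s,\omega)$ does not depend on~$\theta_1$. By periodicity in the phases, it is also unchanged when~$2\pi\e$ is added to all the~$s_j$.

Let~$K>1$ be a constant, to be chosen below independently of~$\e$ and~$N$. We then take~$\e$ small depending on~$K$. The windows are given by
$$\Gamma:=\big\{s\in\R^N\;:\;|s_{h+1}-s_h-\ell-3\log\ell|\le K\ \text{ for } 1\le h<N\big\}.$$

\begin{lemma}\label{MIN}
For each~$s\in\Gamma$, the function~$W(s,\cdot)$ has a unique minimum point~$\omega(s)$ in~$[-1,1]^{N-1}$. It depends smoothly on~$s$ and satisfies~$|\omega_h(s)|\le\e^{1/2}$.
\end{lemma}

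\begin{proof}
On this set~$e^{-d_h}$ is comparable to~$\e\ell^{-3}$. By~\eqref{VAS} and Lemma~\ref{PHASE},
\begin{equation}\label{DOM}
\partial_{\omega_h}W=C_0e^{-d_h}\sin\omega_h+O(\e^{13/8}).
\end{equation}
For the same reasons, the Hessian in~$\omega$ is the diagonal matrix with entries~$C_0e^{-d_h}\cos\omega_h$, plus a symmetric matrix whose rows have absolute sums~$O(\e^{7/4}\ell)$. It is therefore positive definite, and the minimum point is unique.

By~\eqref{DOM}, this point is interior and~$|\omega_h|\le C\e^{5/8}\ell^3\le\e^{1/2}$. Smoothness follows from the implicit function theorem.
\end{proof}

The function~$\Phi(s):=W(s,\omega(s))$ attains its maximum on~$\Gamma$, because~$\Gamma$ is compact modulo the period~$2\pi\e(1,\dots,1)$. We now show that the constraints are inactive.

\begin{lemma}\label{FREE}
If~$K$ is large enough, every maximum point of~$\Phi$ lies in the interior of~$\Gamma$.
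\end{lemma}

\begin{proof}
Suppose that~$s$ is a maximum point and that~$s_{h+1}-s_h$ is an endpoint of its window. Fix~$a\in2\pi\e\Z\cap[\frac12,1]$. We define~$s^*\in\Gamma$ by adding~$a$ to each~$s_j$ with~$j>h$ if this is the lower endpoint, and by subtracting~$a$ if it is the upper one.

Let~$\omega^*:=\omega(s^*)$. Since~$\Phi(s)\le W(s,\omega^*)$, Proposition~\ref{GLUE} gives
\begin{equation}\label{COMP}
\Phi(s^*)-\Phi(s)\ge W_0(s^*,\omega^*)-W_0(s,\omega^*)-C\e^{9/8}.
\end{equation}
Along the segment from~$s$ to~$s^*$, all the gaps lie between~$\ell$ and~$2\ell$. Exactly~$r$ pairs of integers~$j\le h<k$ have~$k-j=r$, so~\eqref{VAS} yields
$$\frac{c_1}{\ell^3}\le-\sum_{j\le h<k}V'(X_k-X_j)\le\frac{c_2}{\ell^3}.$$
Here and below, the positive constants~$c_1,\dots,c_4$ do not depend on~$K$, $\e$ or~$N$.

At the lower endpoint the gap widens, and the exponential term prevails:
$$W_0(s^*,\omega^*)-W_0(s,\omega^*)\ge\big(c_3e^K-c_2\big)\,\e\ell^{-3}.$$
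At the upper endpoint the gap narrows, and the mean flow prevails:
$$W_0(s^*,\omega^*)-W_0(s,\omega^*)\ge\Big(\frac{c_1}2-c_4e^{-K}\Big)\,\e\ell^{-3}.$$
We fix~$K$ so that both brackets are positive. Since~$\e^{9/8}=o(\e\ell^{-3})$, we deduce from~\eqref{COMP} that~$\Phi(s^*)>\Phi(s)$ for small~$\e$. This contradicts the choice of~$s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Let~$s$ be a maximum point of~$\Phi$, and take~$\omega=\omega(s)$ and~$\theta_1=0$. By Lemmas~\ref{MIN} and~\ref{FREE}, this configuration is a critical point of~$W$ and satisfies~\eqref{GAPS}. By Proposition~\ref{FORCE} and Lemma~\ref{BAB}, the corresponding~$w$ describes a solitary wave. Estimate~\eqref{SHAPE} follows from Proposition~\ref{TRAIN}.

The surface determines~$w$ up to a translation, and~\eqref{SHAPE} shows that~$w$ determines~$N$. Hence different values of~$N$ give geometrically distinct waves.
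\end{proof}

\section{Infinite trains and proof of Theorem~\ref{FRONT}}\label{S:FRONT}

Fix~$\e$, and translate the waves of Theorem~\ref{MAIN} so that~$X_1=0$. Subtracting a common multiple of~$2\pi$ from the phases, we may assume~$\theta_1\in[0,2\pi]$. As~$N\to\infty$ along a subsequence, each~$X_j$ and~$\theta_j$ converges. Also, $w$, $v$ and~$A$ converge in~$C^2_{\rm loc}$, keeping their uniform bounds.

All our operators have kernels that are integrable at infinity. Therefore~\eqref{BER}, \eqref{SHAPE} and~\eqref{GAPS} pass to the limit, and so do~\eqref{EQV} and~\eqref{ENV} with~$g=f=0$. The conformal map described in Appendix~\ref{A:BAB} turns the limit into a solution of~\eqref{WW}.

To determine its behavior at~$-\infty$, consider any limit of translates~$w(\cdot+x_r)$ with~$x_r\to-\infty$. It again comes from a solution~$(A,v)$ of~\eqref{EQV} and~\eqref{ENV} with~$g=f=0$. Now~$\|A\|_{C^2}\le C\e^{7/8}$, since no packet is left. By Lemma~\ref{MOD}, used in the norms of Remark~\ref{FIXED} with~$\mu=0$,
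$$\|A\|_{C^2}\le C\big(\|A\|_{C^2}^2+\e^2\big)\|A\|_{C^2}.$$
Thus~$A=0$, and then~$v=0$. This shows that~$w(x)\to0$ as~$x\to-\infty$.\qed

\appendix

\section{Proof of Lemma~\ref{BAB}}\label{A:BAB}

We follow the Riemann--Hilbert argument of~\cite{BDT}. The bounded harmonic extension of~$w$ to the lower half-plane is the imaginary part of a holomorphic function~$P$. The derivative~$P'$ is uniformly small and tends to zero at infinite depth. Hence~$z\mapsto z+P(z)$ is a conformal map onto the region below a graph, with boundary derivative~$\Xi:=1+\Lambda w+iw'$. The stream function~$c\operatorname{Im}z$ has speed~$c/|\Xi|$ on the surface. So it solves~\eqref{WW} precisely when~\eqref{BER} holds.

Write~$\Lambda=\mathcal H\partial_x$, where~$\mathcal H$ is the Hilbert transform. The Frenet formulas give
$$\Big(\frac{w'}{|\Xi|}\Big)'=\kappa\,(1+\Lambda w)\qquad\text{and}\qquad\Big(\frac{1+\Lambda w}{|\Xi|}\Big)'=-\kappa\,w'.$$
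Consequently
$$J'(w)=(w-\kappa)(1+\Lambda w)+\mathcal H\big((w-\kappa)w'\big)-c^2\Lambda w .$$
With~$q:=c^2-2w+2\kappa$, the equation~$J'(w)=0$ reads~$q\,(1+\Lambda w)+\mathcal H(qw')=c^2$, that is,
$$q\,\bar\Xi=c^2-(\mathcal H+i)(qw').$$
The right-hand side extends to a bounded holomorphic function in the lower half-plane, and so does~$\Xi$. Their product~$q|\Xi|^2$ is real on~$\R$ and is therefore constant. Letting~$x\to\infty$, we find that the constant is~$c^2$. This is~\eqref{BER}.\qed

\section{Proof of Lemma~\ref{OP}}\label{A:OP}

If~$T$ is a convolution operator, then
$$\delta_hTf=T\delta_hf+[\chi_h,T]\,\partial_xf.$$
For~(i), we must therefore show that~$T$ is bounded with the weights~$1$ and~$\rho_h$, and that~$[\chi_h,T]\partial_x$ maps the unweighted space into the weighted one.

We write~$T=T_1+T_2$. Here~$T_1$ is a pseudodifferential operator of order~$r$ with kernel supported in~$[-1,1]$. The kernel~$k$ of~$T_2$ is smooth, with~$|k|\le C(1+|x|)^{-2}$, and each of its derivatives is~$O((1+|x|)^{-3})$.

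Both~$T_1$ and~$[\chi_h,T_1]\partial_x$ have order~$r$, uniformly in~$\e$, and so they obey the classical H\"older estimates. The weight is harmless for~$T_1$, since it is comparable to a constant on intervals of fixed length. It is harmless for the commutator too, whose output is supported in~$\{|X-z_h|\le2\}$.

For~$T_2$ we use
$$\int\frac{dy}{(1+|x-y|)^2\,\big(1+(\e y-z_h)^2\big)}\le\frac C{1+(\e x-z_h)^2},$$
which follows by splitting the integral according to whether~$|\e y-z_h|\ge\frac12|\e x-z_h|$. Next, regarding~$\chi_h$ as a function of~$x$, we have
$$[\chi_h,T_2]\,\partial_xf(x)=\int\Big(\big(\chi_h(x)-\chi_h(y)\big)\,k'(x-y)+\chi_h'(y)\,k(x-y)\Big)f(y)\,dy .$$
This is always at most~$C\|f\|_{C^0}$. If~$|X-z_h|\ge2$, the integrand vanishes unless~$|x-y|\ge|X-z_h|/(2\e)$. Since~$\int|\chi_h'|\le C$, the bound then improves to~$C|X-z_h|^{-2}\|f\|_{C^0}$. Derivatives in~$x$ are treated in the same way. This proves~(i).

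In~(ii), the claim on~$\partial_X$ is immediate. The claim on~$\Lambda_X$ follows from the argument above, performed in the variable~$X$, because~$\delta_h=R_h+\e\chi_h\partial_X$ when~$\nu=0$.

For~(iii), multiplication by~$e^{i\nu x}$ intertwines the two versions of~$\delta_h$ and turns~$p(D)$ into~$p(D-\nu)$. This operator has a Schwartz kernel, so we may take~$T_1=0$, and only~$C^0$ norms of the input are needed. The bound on~$\cX^k_\nu$ follows by differentiating in~$X$.

Finally, $p(D)A=\int\check p(t)\,A(X-\e t)\,dt$ with~$\check p$ in the Schwartz class. The translation by~$y$ in the variable~$X$ has norm at most~$C(1+y^2)$ from~$\cX^{k+1}_\nu$ to~$\cX^k_\nu$. Indeed, $\chi_h-\chi_h(\cdot-y)$ is supported in~$\{|X-z_h|\le1+|y|\}$. The last claim of the lemma now follows from Taylor's formula for~$A(X-\e t)$ with integral remainder.\qed

\end{document}
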